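\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Tag}{Tag}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\poly}{poly}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\cP}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\Ppoly}{\mathrm{P}/\mathrm{poly}}
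\newcommand{\SAT}{\mathrm{SAT}}
\newcommand{\CSAT}{\mathrm{CSAT}}
\newcommand{\USAT}{\mathrm{USAT}}
\newcommand{\LT}{\mathrm{LT}_1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}
\title{Reducing SAT to One Threshold Gate\\ Implies $\mathrm{P}=\mathrm{NP}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Mahaney proved that no sparse set is NP-hard under many-one reductions unless
$\cP=\NP$. Agrawal and Arvind claimed the same for languages accepted by a
single nonuniform weighted threshold gate. Buhrman, Fortnow, Hitchcock, and
Loff found that proof to be incorrect and derived the weaker collapse
$\PH=\cP^{\NP}$. We prove the claim: if a polynomial-time map sends the
satisfiable and the unsatisfiable formulas of each length to opposite sides of
some hyperplane, then $\cP=\NP$. The hyperplane may have arbitrary real
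coefficients and an arbitrarily small margin. It follows that Mahaney's theorem
holds for disjunctive truth-table reductions, a case open since the early
1990s, and for majority reductions.

The proof compiles a pool of circuits into one circuit whose satisfying
assignments carry a tag, and restricts the tag to small-bias affine regions.
Each possible tag predicts which restrictions are satisfiable. By Forster's
sign-rank bound, fewer than $2D^2$ of these predictions agree with any
halfspace in dimension $D$, and linear programming identifies them. The
surviving tags steer a deterministic descent along flags of subspaces, which
ends at a satisfying assignment. Bounded truth-table reductions to general
threshold gates remain open.
\end{abstract}
\vspace{6pt}
\noindent\textbf{Keywords:} sparse sets; threshold gates; tagged gadgets;
sign-rank; disjunctive reductions.

\section{Introduction}
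\label{sec:intro}
A language belongs to $\LT$ if, for every length $k$, there are
$w_k\in\R^k$ and $\theta_k\in\R$ such that its strings of length $k$ are
exactly the $y\in\{0,1\}^k$ with $\ip{w_k}{y}\ge\theta_k$. A many-one reduction
from $\SAT$ to such a language is a polynomial-size circuit family for $\SAT$
in which only the output gate is nonuniform. Agrawal and Arvind~\cite{AA96}
stated that such a reduction forces $\cP=\NP$. Buhrman, Fortnow, Hitchcock, and
Loff (BFHL)~\cite{BFHL13} reported that the proof is incorrect. They showed
that $\PH=\cP^{\NP}$ follows, and left the original assertion open.

This question contains an older one. A set is sparse if it has polynomially
many strings of each length. An NP-hard sparse set implies $\cP=\NP$ when the
reduction is many-one~\cite{Mah82}, bounded truth-table~\cite{OW91}, or
conjunctive~\cite{AHH93,RR92}. The disjunctive case has remained open; see
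\cite[Chapter~1]{HO02}. There the known consequences are
$\NP=\mathrm{RP}$~\cite{CNS96} and $\PH=\cP^{\NP}$~\cite{AKM96}. BFHL showed
that a disjunctive reduction to a sparse set yields a many-one reduction to
$\LT$.

We settle both questions, using tagged gadgets similar to those that Ben
Daniel~\cite{BD26} introduced for witness isolation. All reductions below are
deterministic and run in polynomial time.

\subsection{One nonuniform gate, and disjunctive reductions to sparse sets}
\begin{theorem}[Threshold collapse]
\label{thm:mainintro}
$\SAT$ many-one reduces to a language in $\LT$ if and only if $\cP=\NP$.
\end{theorem}

The weights need not be computable, and no margin is assumed. The reduction may
also output integer vectors in place of bit strings.
Theorem~\ref{thm:collapse} proves the statement in this form. Its algorithm
never computes a hyperplane that is correct on all formulas of a given length.

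\begin{theorem}[Sparse hard sets]
\label{thm:sparseintro}
Let $S$ be sparse. Each of the following implies $\cP=\NP$.
\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item $\SAT$ reduces to $S$ by a disjunctive truth-table reduction.
\item $\SAT$ reduces to $S$ by a majority truth-table reduction.
\item $\SAT$ reduces by a bounded truth-table reduction to a set that reduces
to $S$ disjunctively or conjunctively.
\end{enumerate}
\end{theorem}

A disjunctive, conjunctive, or majority reduction outputs a list of strings. It
accepts when, respectively, at least one, all, or more than half of the entries
lie in $S$. A bounded truth-table reduction makes a constant number of
nonadaptive queries. Part~(c) includes the many-one, bounded truth-table, and
conjunctive theorems cited above, and its conjunctive half is known
\cite{AHH93}. Section~\ref{sec:sparse} derives all three parts from the
threshold collapse.

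\paragraph{Proof overview.}
Split the inputs of a circuit $H$ into a tag $t\in\F_2^d$ and other variables,
and suppose all satisfying assignments have the same tag $t^*$. Restricting the
tag to the region $\{t:a\cdot t=0\}$ gives a circuit that is satisfiable exactly
when $a\cdot t^*=0$. The assumed reduction turns this circuit into a point of
$\R^D$. Here $D$ depends on the size of $H$ but not on how many regions we use.
Every tag labels these points by signs, and the labeling of $t^*$ comes from a
halfspace. If $a$ ranges over a small-bias set, distinct tags give almost
orthogonal labelings. Forster's bound then leaves fewer than $2D^2$ tags whose
labelings come from halfspaces.

We apply this to two gadgets. The first finds a solution of a circuit that has
few solutions. The second compiles a pool of circuits, and its tag records which
members are satisfiable.

To solve an arbitrary satisfiable circuit, we keep a list of subspaces, at least
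half of which contain solutions. If one contains only a few, the first gadget
finds one. Otherwise most small-bias hyperplane sections of these subspaces
still contain solutions, and we pass to the sections. The list grows, so we
replace it by a sample that is accurate for every surviving tag of the second
gadget. The sample size depends only logarithmically on the number of those
tags. The list therefore has the same size at every level of the descent.

\paragraph{The remaining range.}
With unrestricted truth-table reductions to $\LT$, the hypothesis becomes
$\NP\subseteq\Ppoly$. Our results leave open the range between one query and
polynomially many, beginning with the conjunction of two general threshold
queries. They also leave open reductions that make $O(\log n)$ queries to a
sparse set and apply an arbitrary truth table.

\paragraph{Organization.}
Section~\ref{sec:prelim} defines feature maps and states the imported tools.
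Section~\ref{sec:tags} bounds the separable tags, proves the collapse, and
treats sparse sets. Section~\ref{sec:limits} examines how far the hypothesis can
be relaxed. Section~\ref{sec:related} identifies the sources of the ideas used.

\section{Preliminaries}
\label{sec:prelim}
We write $\ip{u}{v}$ for the real inner product and $a\cdot t$ for the inner
product over $\F_2$. The symbol $\log$ has base two and $\ln$ has base $e$.
Expectations over a finite index set are uniform.

\subsection{Circuits and feature maps}
Fix a standard encoding of Boolean circuits in which a circuit $C$ has at most
$|C|$ inputs, where $|C|$ is the length of its description. Its set of
satisfying assignments is $\Sol(C)$, and $\CSAT$ is the language of satisfiable
circuits.

\begin{definition}[Linear separability]
\label{def:separable}
A \emph{feature map} is a polynomial-time algorithm that takes $1^L$ and a
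string $x$ with $|x|\le L$ and outputs a vector $F_L(x)\in\Z^{D(L)}$, with
entries in binary. The dimension $D(L)\ge1$ depends only on $L$. The map
\emph{separates} a promise problem if, for every $L$, some
$w_L\in\R^{D(L)}$ satisfies
\[
 \ip{w_L}{F_L(x)}>0\ \text{ on YES instances},\qquad
 \ip{w_L}{F_L(x)}<0\ \text{ on NO instances}
\]
of length at most $L$. A language is \emph{linearly separable} if some feature
map separates it from its complement.
\end{definition}

The dimension $D(L)$ is polynomially bounded, and it can be read from any output
of $F_L$.

\begin{lemma}[Normal form]
\label{lem:normal}
Every language in $\LT$ is linearly separable. If $A$ many-one reduces to a
linearly separable language, then $A$ is linearly separable.
\end{lemma}
\begin{proof}
There are finitely many strings of length $k$. We may therefore lower
$\theta_k$ slightly so that the same strings are accepted and none lies on the
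boundary. Give $F_L(y)$ one block of $k+1$ coordinates for each $0\le k\le L$.
Block $|y|$ equals $(y,1)$, and the other blocks are zero. Let block $k$ of
$w_L$ be $(w_k,-\theta_k)$. This proves the first statement.

For the second, let $f$ be the reduction and let the polynomial $p$ bound
$|f(x)|$ by $p(L)$ whenever $|x|\le L$. Use the features $F_{p(L)}(f(x))$ and the
weights $w_{p(L)}$.
\end{proof}

\subsection{Small-bias linear forms}
A sequence $(a_\omega)_{\omega\in\Omega}$ in $\F_2^n$ is
\emph{$\beta$-biased} if $|\E_\omega(-1)^{a_\omega\cdot t}|\le\beta$ for every
nonzero $t\in\F_2^n$. We use the powering construction of Alon, Goldreich,
H{\aa}stad, and Peralta.

\begin{lemma}[Small-bias sequences {\cite{NN93,AGHP92}}]
\label{lem:bias}
For integers $n\ge1$ and $B\ge2$, a $(1/B)$-biased sequence in $\F_2^n$ with
$|\Omega|\le4n^2B^2$ can be listed in time $\poly(n,B)$.
\end{lemma}
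\begin{proof}
Put $r=\lceil\log(nB)\rceil$. Construct $\F_{2^r}$ by exhaustive search for an
irreducible polynomial, and identify it additively with $\F_2^r$. For
$\omega=(u,v)\in\F_{2^r}\times\F_2^r$, let coordinate $i$ of $a_\omega$ be
$u^{i-1}\cdot v$. Then $a_\omega\cdot t=P_t(u)\cdot v$, where
$P_t(X)=\sum_{i=1}^n t_iX^{i-1}$. Averaging over $v$ gives
$\E_\omega(-1)^{a_\omega\cdot t}=\Pr_u[P_t(u)=0]$. For $t\ne0$ this is at most
$(n-1)/2^r\le1/B$. Finally, $|\Omega|=4^r\le4n^2B^2$.
\end{proof}

\subsection{Sign-rank and linear programming}
The collapse proof imports two results. One is that feasibility of a system of
rational linear inequalities is decidable in deterministic polynomial
time~\cite{Kha79}. The other is the following bound, in which $\|\cdot\|$ is the
spectral norm.

\begin{theorem}[Forster {\cite{For02}}]
\label{thm:forster}
Let $X,Y$ be nonempty finite sets and $A\in\{-1,1\}^{X\times Y}$. If there are
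vectors $u_x,v_y\in\R^D$ with $A_{x,y}\ip{u_x}{v_y}>0$ for all $x,y$, then
$D\ge\sqrt{|X||Y|}/\|A\|$.
\end{theorem}

\section{Tagged gadgets and separable tags}
\label{sec:tags}
In Sections~\ref{sec:regions}--\ref{sec:descent}, assume that a feature map $F$
of dimension $D(\cdot)$ separates $\CSAT$ with weights $w_L$. The algorithms
call $F$. The weights appear only in the analysis.

\subsection{Regions and separable tags}
\label{sec:regions}
\begin{definition}[Tagged circuit and regions]
A \emph{tagged circuit} $H(t,x)$ has $d\ge1$ distinguished inputs $t$ and
possibly further inputs $x$. Put
\[
 \Tag(H)=\{t\in\F_2^d:H(t,x)=1\text{ for some }x\}.
\]
Write $t_{\le j}$ for the first $j$ bits of $t$. For $1\le j\le d$ and
$a\in\F_2^j$, define
\[
 K_a=\{t\in\F_2^d:a\cdot t_{\le j}=0\},\qquad
 H_a(t,x)=H(t,x)\wedge[t\in K_a].
\]
\end{definition}

Each $H_a$ adds $O(d)$ gates to $H$. Hence there is a fixed polynomial $q$ with
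$|H_a|\le q(|H|)$ for all $j$ and $a$. In particular, one weight vector
classifies all these restrictions, however many of them we examine.

The next lemma is the standard consequence of Forster's theorem for nearly
uncorrelated halfspaces; compare Sherstov~\cite{She08}.

\begin{lemma}[Few separable tags]
\label{lem:fewtags}
Let $D\ge1$ and $B=2D^2$. Let $(a_\omega)_{\omega\in\Omega}$ be
$(1/B)$-biased in $\F_2^j$, and let $p_\omega\in\R^D$ be arbitrary points. Call
$t\in\F_2^j$ \emph{separable} if some $w\in\R^D$ satisfies
\begin{equation}
 (-1)^{a_\omega\cdot t}\ip{w}{p_\omega}>0
 \qquad\text{for all }\omega\in\Omega.
 \label{eq:separable}
\end{equation}
Then fewer than $B$ vectors $t$ are separable.
\end{lemma}
\begin{proof}
Suppose $X$ is a set of exactly $B$ separable vectors, and let
$A_{t,\omega}=(-1)^{a_\omega\cdot t}$ for $t\in X$ and $\omega\in\Omega$. The
diagonal entries of $AA^{\mathsf T}$ equal $|\Omega|$. Its $(t,t')$ entry for
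$t\ne t'$ is $\sum_\omega(-1)^{a_\omega\cdot(t+t')}$, which has absolute value at
most $|\Omega|/B$. Bounding the largest eigenvalue by the largest absolute row
sum gives
\[
 \|A\|^2\le|\Omega|\Bigl(1+\frac{B-1}{B}\Bigr)<2|\Omega|.
\]
The vectors $w$ from \eqref{eq:separable} and the points $p_\omega$ realize the
signs of $A$ in $\R^D$. Theorem~\ref{thm:forster} yields
$D^2\ge B|\Omega|/\|A\|^2>B/2=D^2$, a contradiction.
\end{proof}

\begin{lemma}[Tag decoding]
\label{lem:decode}
There is a polynomial-time algorithm that maps every tagged circuit $H$ to a set
$\Dec(H)\subseteq\F_2^d$ with $|\Dec(H)|<2D(q(|H|))^2$. If
$\Tag(H)=\{t^*\}$, then $t^*\in\Dec(H)$.
\end{lemma}
\begin{proof}
Put $L=q(|H|)$, $D=D(L)$, and $B=2D^2$. Let $\Lambda_0$ contain only the empty
string. For $j=1,\ldots,d$, proceed as follows.
\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item List a $(1/B)$-biased sequence $(a_\omega)$ in $\F_2^j$, and compute
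$p_\omega=F_L(H_{a_\omega})$ for each $\omega$.
\item Let $\Lambda_j$ consist of the one-bit extensions of members of
$\Lambda_{j-1}$ that are separable with respect to these $a_\omega$ and
$p_\omega$.
\end{enumerate}
Return $\Lambda_d$.

After scaling $w$, condition \eqref{eq:separable} is equivalent to feasibility of
the inequalities $(-1)^{a_\omega\cdot t}\ip{w}{p_\omega}\ge1$. This system has
polynomial size and integer coefficients. Lemma~\ref{lem:fewtags} gives
$|\Lambda_j|<B$ for every $j$, with no assumption on $H$. Thus the algorithm
solves at most $2Bd$ linear programs and runs in polynomial time.

Suppose $\Tag(H)=\{t^*\}$. Then $H_{a_\omega}$ is satisfiable exactly when
$a_\omega\cdot t^*_{\le j}=0$. So $\ip{w_L}{p_\omega}$ is positive when this
parity is zero and negative when it is one. Hence $w=w_L$ satisfies
\eqref{eq:separable} for $t=t^*_{\le j}$. By induction,
$t^*_{\le j}\in\Lambda_j$ for all $j$.
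\end{proof}

\subsection{The chain gadget and the pool gadget}
A circuit with many solutions usually has many tags. The following gadgets have a
single tag once an integer parameter has the right value. There are few values,
so we try them all.

\begin{definition}[Gadgets]
\label{def:gadgets}
For a circuit $E$ with at least one input and an integer $s\ge1$, the
\emph{chain gadget} is
\[
 U_{E,s}(t,x^2,\ldots,x^s)
 =E(t)\wedge\bigwedge_{i=2}^sE(x^i)\wedge[t<x^2<\cdots<x^s],
\]
where the order is lexicographic and $U_{E,1}=E$. For a pool
$Q=(E_1,\ldots,E_M)$ of circuits and $0\le s\le M$, the \emph{pool gadget} has
tag $t\in\{0,1\}^M$ and one block of inputs for each member:
\[
 H_{Q,s}(t,x^1,\ldots,x^M)
 =[t\text{ has exactly $s$ ones}]\wedge
  \bigwedge_{i=1}^M\bigl([t_i=0]\vee E_i(x^i)\bigr).
\]
\end{definition}

\begin{lemma}[Circuits with few solutions]
\label{lem:chain}
Given $E$ and $B\ge1$, a procedure running in time $\poly(|E|,B)$ either returns
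a member of $\Sol(E)$ or reports failure. It does not fail when
$1\le|\Sol(E)|\le B$.
\end{lemma}
\begin{proof}
Evaluate $E$ on each member of $\bigcup_{s=1}^B\Dec(U_{E,s})$, and return a
solution if one occurs. If $s=|\Sol(E)|$ lies in $\{1,\ldots,B\}$, a satisfying
assignment of $U_{E,s}$ must list all of $\Sol(E)$ in increasing order. The only
tag is then the least solution, and Lemma~\ref{lem:decode} finds it.
\end{proof}

\begin{lemma}[The tag of a pool]
\label{lem:pool}
Let $t_Q\in\{0,1\}^M$ have a one in position $i$ exactly when $E_i$ is
satisfiable. The set
\[
 \Lambda(Q)=\bigcup_{s=0}^M\Dec(H_{Q,s})
\]
is computable in polynomial time and contains $t_Q$.
\end{lemma}
\begin{proof}
The blocks use disjoint variables. A satisfiable member places no condition on
the tag, while an unsatisfiable member $E_i$ confines it to the region $t_i=0$.
So $\Tag(H_{Q,s})$ consists of the weight-$s$ vectors that lie coordinatewise
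below $t_Q$. When $s$ is the weight of $t_Q$, this set is $\{t_Q\}$. Apply
Lemma~\ref{lem:decode}.
\end{proof}

\subsection{A common sample for the surviving tags}
We cannot tell which member of $\Lambda(Q)$ is $t_Q$. We therefore choose a
sample of the pool that is accurate for all of them, by the method of pessimistic
estimators~\cite{Rag88}.

\begin{lemma}[Common sample]
\label{lem:sample}
Let $\Lambda\subseteq\{0,1\}^M$ be nonempty, let $\varepsilon=1/r$ for an integer
$r\ge1$, and let $m\ge4\varepsilon^{-2}\ln|\Lambda|$ be a positive integer. In
time $\poly(M,|\Lambda|,m,r)$ one can find indices $i_1,\ldots,i_m$, not
necessarily distinct, such that
\[
 \frac1m\sum_{k=1}^m v_{i_k}\ge\frac1M\sum_{i=1}^M v_i-\varepsilon
 \qquad\text{for every }v\in\Lambda.
\]
\end{lemma}
\begin{proof}
Put $\lambda=\varepsilon/2$. For $v\in\Lambda$ let $\mu_v=\E_iv_i$ and
$y_{v,i}=\mu_v-v_i$, so that $|y_{v,i}|\le1$ and $\E_iy_{v,i}=0$. Define
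\[
 \Phi_k=\sum_{v\in\Lambda}\prod_{h=1}^k(1+\lambda y_{v,i_h}),
 \qquad\Phi_0=|\Lambda|.
\]
Given $i_1,\ldots,i_{k-1}$, the average of $\Phi_k$ over the $M$ choices of $i_k$
is $\Phi_{k-1}$. Choose $i_k$ to minimize $\Phi_k$. Each product has denominator
dividing $(2rM)^k$ and is at most $2^k$, so exact arithmetic takes polynomial
time.

All products are positive, and hence each is at most $\Phi_m\le|\Lambda|$ at the
end. Since $\ln(1+z)\ge z-z^2$ for $|z|\le1/2$, every $v$ satisfies
\[
 \lambda\sum_{k=1}^my_{v,i_k}-m\lambda^2\le\ln|\Lambda|.
\]
Dividing by $\lambda m$ gives
$\frac1m\sum_ky_{v,i_k}\le\lambda+\ln|\Lambda|/(\lambda m)\le\varepsilon$.
\end{proof}

\subsection{The collapse theorem}
\label{sec:descent}
\begin{lemma}[One step down a flag]
\label{lem:flag}
Let $(a_\omega)$ be $(1/B)$-biased in $\F_2^n$, and let $T\subseteq\F_2^n$ have
at least $B$ points. The form $x\mapsto a_\omega\cdot x$ is constant on $T$ for
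at most a $2/B$ fraction of the indices $\omega$.
\end{lemma}
\begin{proof}
Let $g(\omega)=\bigl(\E_{x\in T}(-1)^{a_\omega\cdot x}\bigr)^2\ge0$. Separating
the pairs $x=x'$ from the others gives
\[
 \E_\omega g(\omega)=\E_{x,x'\in T}\,\E_\omega(-1)^{a_\omega\cdot(x+x')}
 \le\frac1{|T|}+\frac1B\le\frac2B.
\]
If the form is constant on $T$, then $g(\omega)=1$. Markov's inequality finishes
the proof.
\end{proof}

\begin{theorem}[Separability collapse]
\label{thm:collapse}
If $\CSAT$ is linearly separable, then $\cP=\NP$.
\end{theorem}
\begin{proof}
Let $C$ have length $N$ and $n$ inputs. Circuits with $n=0$, or with $N$ below a
constant $N_0$ fixed later, are decided by brute force. Otherwise put
\[
 B=8n,\qquad\varepsilon=\frac2B=\frac1{4n},\qquad m=N^3.
\]
List a $(1/B)$-biased sequence $(a_\omega)_{\omega\in\Omega}$ in $\F_2^n$ with
$|\Omega|\le256n^4$.

Represent a linear subspace $W\subseteq\F_2^n$ by at most $n$ independent linear
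equations, and let $C_W(x)=C(x)\wedge[x\in W]$. Call $W$ \emph{live} if $C_W$ is
satisfiable. For $W\ne\{0\}$ and $\omega\in\Omega$, define a subspace $W^\omega$
of dimension $\dim W-1$ as follows. If the form $a_\omega$ does not vanish on all
of $W$, put $W^\omega=\{x\in W:a_\omega\cdot x=0\}$. Otherwise put
$W^\omega=\{x\in W:x_i=0\}$, where $i$ is the first coordinate that does not
vanish on all of $W$.

\emph{The algorithm.}
For $j=n,n-1,\ldots,0$, it holds a list $\W_j$ of exactly $m$ subspaces of
dimension $j$, with repetitions allowed. The list $\W_n$ consists of $m$ copies
of $\F_2^n$. Level $j$ has three steps.
\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item For each $W$ in $\W_j$, run the procedure of Lemma~\ref{lem:chain} on
$C_W$ with bound $B$. Accept if it returns a solution. If all runs fail and
$j=0$, reject.
\item Form the pool $Q$ of the $M=m|\Omega|$ circuits $C_{W^\omega}$, one for each
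entry $W$ of $\W_j$ and each $\omega\in\Omega$. Compute $\Lambda(Q)$.
\item Apply Lemma~\ref{lem:sample} to $\Lambda(Q)$ with parameters $\varepsilon$
and $m$. The subspaces at the $m$ chosen positions form $\W_{j-1}$.
\end{enumerate}

\emph{Resources.}
Each circuit $C_W$ is built afresh from $C$ and at most $n$ equations, and
$M\le256N^7$. So the length of $Q$ is bounded by a polynomial in $N$ that does
not depend on the level. By Lemma~\ref{lem:pool}, there is a constant $c$,
depending only on the feature map, with $|\Lambda(Q)|\le N^c$ for $N\ge2$. Choose
$N_0\ge2$ so that $64c\ln N\le N$ for all $N\ge N_0$. Then
\begin{equation}
 4\varepsilon^{-2}\ln|\Lambda(Q)|\le64cN^2\ln N\le N^3=m,
 \label{eq:samplesize}
\end{equation}
as step~(3) requires. There are $n+1$ levels, and each takes polynomial time.

\emph{Correctness.}
The algorithm accepts only after finding a satisfying assignment of $C$.
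Conversely, suppose that $C$ is satisfiable and the algorithm never accepts. Let
$\alpha_j$ be the fraction of live entries of $\W_j$. Then $\alpha_n=1$.

Fix $j\ge1$ and a live entry $W$ of $\W_j$, and put $T=\Sol(C)\cap W$. Step~(1)
failed on $W$, so $|T|>B$. By Lemma~\ref{lem:flag}, the form $a_\omega$ takes both
values on $T$ for at least a $1-\varepsilon$ fraction of the indices $\omega$.
For each such index, $a_\omega$ does not vanish on all of $W$, and $W^\omega$
contains a point of $T$. Thus the fraction of satisfiable members of $Q$ is at
least $(1-\varepsilon)\alpha_j\ge\alpha_j-\varepsilon$.

This fraction is the mean of the coordinates of $t_Q$, and $t_Q\in\Lambda(Q)$ by
Lemma~\ref{lem:pool}. Taking $v=t_Q$ in Lemma~\ref{lem:sample} gives
$\alpha_{j-1}\ge\alpha_j-2\varepsilon$. Consequently
\[
 \alpha_0\ge1-2n\varepsilon=\tfrac12.
\]
So $\W_0$ has a live entry $W$. It has dimension zero, so $C_W$ has exactly one
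solution, and step~(1) accepts at level zero. This contradiction shows that the
algorithm decides $\CSAT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mainintro}]
If $\SAT$ reduces to a language in $\LT$, then so does $\CSAT$.
Lemma~\ref{lem:normal} and Theorem~\ref{thm:collapse} give $\cP=\NP$. If
$\cP=\NP$, the reduction can output the answer as one bit, and the language
$\{1\}$ belongs to $\LT$.
\end{proof}

\subsection{Reductions to sparse sets}
\label{sec:sparse}
BFHL turn disjunctive and majority reductions to sparse sets into reductions to
$\LT$. We prove a version for polynomials of constant degree, which also covers
Theorem~\ref{thm:sparseintro}(c).

\begin{definition}[Polynomial threshold reduction]
Associate a variable $X_z$ with every string $z$. A \emph{polynomial threshold
reduction} from $A$ to $S$ maps $x$, in polynomial time, to an integer polynomial
$P_x$ written as a sum of monomials. Its degree is at most a constant $k$, and
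the absolute values of its coefficients sum to at most $\poly(|x|)$. Write
$P_x(S)$ for its value when $X_z=1$ for $z\in S$ and $X_z=0$ otherwise. We
require that $x\in A$ if and only if $P_x(S)>0$.
\end{definition}

\begin{lemma}[From sparse sets to halfspaces]
\label{lem:sparse}
If $A$ has a polynomial threshold reduction to a sparse set $S$, then $A$ is
linearly separable.
\end{lemma}
\begin{proof}
Fix $L$ and consider inputs with $|x|\le L$. There are polynomial bounds
$\ell=\ell(L)$ on the lengths of the strings indexing variables of $P_x$, and
$R=R(L)\ge1$ on the absolute sum of its coefficients. Encode all tuples of between
one and $k$ strings of length at most $\ell$ injectively and efficiently as
vectors in $\F_2^\nu$, with $\nu=\poly(L)$. Let $S'$ be the set of codes of tuples
whose entries all lie in $S$. Sparseness gives a polynomial $s=s(L)\ge1$ with
$|S'|\le s$. Replacing each nonconstant monomial by the code $z_i$ of its tuple,
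we have
\[
 P_x(S)=c_0+\sum_{i\ge1}c_i\,[z_i\in S'],\qquad\sum_{i\ge1}|c_i|\le R.
\]

Take a $(1/B)$-biased sequence in $\F_2^\nu$ with $B=4sR$, and define
\[
 e(z)=\bigl((-1)^{a_\omega\cdot z}\bigr)_{\omega\in\Omega},
 \qquad u=\frac1{|\Omega|}\sum_{z'\in S'}e(z').
\]
In $\ip{u}{e(z)}$, the term $z'=z$ contributes one if it is present, and every
other term contributes at most $1/B$ in absolute value. Hence $\ip{u}{e(z)}$ is
within $s/B$ of $[z\in S']$. Put
\[
 F_L(x)=\Bigl(2c_0-1,\ \sum_{i\ge1}c_i\,e(z_i)\Bigr),\qquad w_L=(1,2u).
\]
The map $F$ is computable in polynomial time without access to $S$. The number
$\ip{w_L}{F_L(x)}$ is within $2Rs/B=1/2$ of the odd integer $2P_x(S)-1$. It is
therefore positive for $x\in A$ and negative otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparseintro}]
By Lemmas~\ref{lem:sparse} and~\ref{lem:normal} and
Theorem~\ref{thm:collapse}, it suffices to give a polynomial threshold reduction
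from $\SAT$ to $S$. For a query list $z_1,\ldots,z_h$, use $\sum_iX_{z_i}$ in
case~(a) and $2\sum_iX_{z_i}-h$ in case~(b).

In case~(c), we may assume that the outer reduction makes exactly $k\ge1$
queries. The inner reduction turns query $i$ into a list of strings. Let $y_i$ be
the sum over that list of $X_z$ in the disjunctive case, and of $1-X_z$ in the
conjunctive case. At $S$, each $y_i$ is a nonnegative integer, and the answer to
query $i$ is determined by whether $y_i>0$. For $I\subseteq\{1,\ldots,k\}$, let
$\sigma_I=1$ if the outer reduction accepts when $I$ is the set of positive
$y_i$, and let $\sigma_I=-1$ otherwise. Define
\[
 P_x=\sum_{I\subseteq\{1,\ldots,k\}}\sigma_I\,2^{k|I|}\prod_{i\in I}y_i.
\]
As $k$ is constant, the expansion of $P_x$ has polynomial size and a polynomially
bounded absolute coefficient sum.

Let $I^*$ be the actual set of positive $y_i$. Terms with $I\not\subseteq I^*$
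vanish. There are fewer than $2^k$ terms with $I\subsetneq I^*$. Each has absolute
value at most $2^{-k}$ times that of the term for $I^*$, since $y_i\ge1$ on
$I^*$. Thus $P_x(S)$ has sign $\sigma_{I^*}$, as required.
\end{proof}

\section{Sharpness and the limit of tag decoding}
\label{sec:limits}
The polynomial dependence on $D$ in Lemma~\ref{lem:fewtags} is necessary. For any
distinct tags $t^1,\ldots,t^D$, the points
$p_\omega=((-1)^{a_\omega\cdot t^i})_{i\le D}$ make all $D$ of them separable,
using the coordinate vectors as weights. We next consider three ways of relaxing
the hypothesis of the collapse.

\begin{proposition}[Larger feature maps]
\label{prop:larger}
Allow the feature map to run in time $T(L)\ge L$, where $T$ is nondecreasing and
$\log T(L)\le L^{o(1)}$. If it separates $\CSAT$, then $\CSAT$ is decidable in
deterministic time $O(T(N^c)^c)$ for some constant $c$.
\end{proposition}
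\begin{proof}
Run the algorithm of Theorem~\ref{thm:collapse}. The sizes of its gadgets do not
depend on the feature map, so every call to $F_L$ has $L\le N^{c_1}$ for a
constant $c_1$. The dimension and bit length of each feature vector are at most
$T(N^{c_1})$. Hence $|\Lambda(Q)|\le2(M+1)T(N^{c_1})^2$ and
$\ln|\Lambda(Q)|\le N^{o(1)}$. The requirement
$4\varepsilon^{-2}\ln|\Lambda(Q)|\le m$ from \eqref{eq:samplesize} still holds
for large $N$. Every step takes time polynomial in $T(N^{c_1})$, and the
correctness proof is unchanged.
\end{proof}

For example, a separating feature map of quasipolynomial cost puts $\NP$ in
deterministic quasipolynomial time.

Let $\USAT$ be the promise problem of distinguishing circuits with exactly one
solution from circuits with none.

\begin{proposition}[Separation on unique instances]
\label{prop:unique}
Some feature map separates $\USAT$ if and only if $\USAT$ has a deterministic
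polynomial-time algorithm.
\end{proposition}
\begin{proof}
Given a separating map and a circuit $C$ with at least one input, treat all
inputs of $C$ as the tag. Accept if $\Dec(C)$ contains a solution. If $C$ has
exactly one solution, then every $C_a$ has at most one. These are the only
circuits on which the proof of Lemma~\ref{lem:decode} uses separation, so the
solution is found. For the converse, output the answer as a single feature in
$\{-1,1\}$.
\end{proof}

This weaker hypothesis gives $\NP=\mathrm{RP}$ by Valiant and
Vazirani~\cite{VV86}. No relativizing argument derives $\cP=\NP$ from it: Beigel,
Buhrman, and Fortnow~\cite{BBF98} construct an oracle with
$\cP=\oplus\cP$ and $\NP=\mathrm{EXP}$. Theorem~\ref{thm:collapse} uses more. Its
pool gadgets have a single tag, but they may have exponentially many satisfying
assignments.

\begin{remark}[Several threshold queries]
Every tally language lies in $\LT$, and polynomial advice can be read from a tally
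language by nonadaptive queries. Also $\LT\subseteq\Ppoly$, because each threshold
function has integer weights of polynomial bit length~\cite{Mur71}. Thus $\SAT$
truth-table reduces to a language in $\LT$ exactly when $\NP\subseteq\Ppoly$.
Extending Theorem~\ref{thm:mainintro} to such reductions would strengthen the
Karp--Lipton collapse~\cite{KL80} all the way to $\cP=\NP$. Already for the
conjunction of two threshold queries, we have no replacement for
Lemma~\ref{lem:fewtags} or for its linear-programming test.
\end{remark}

\section{Relation to witness isolation, sparse sets, and learning}
\label{sec:related}
Our terminology follows Ben Daniel~\cite{BD26}, whose construction resembles ours. That paper compiles a pool into
one tagged circuit, lets an unsatisfiable member confine the tag to an affine
region, and follows a set of points down a flag of subspaces. Its conclusion is
nonuniform: the testers receive witnesses as advice, and their common seed list is
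fixed by a union bound over all descriptions. Our pool gadget uses the coordinate
regions $t_i=0$ and a weight condition. The common sample of
Lemma~\ref{lem:sample} is analogous to the seed list. It has to serve only the
separable tags, so it can be computed. Fixing the number of positive instances is
the census technique used by Mahaney~\cite{Mah82} and Kadin~\cite{Kad89}, and
cutting a solution set by linear equations goes back to~\cite{VV86}.

Cai, Naik, and Sivakumar~\cite{CNS96} recover a unique witness from a sparse hard
set by asking for symbols of an error-correcting encoding of that witness.
Sivakumar~\cite{Siv99} develops the same method in another setting. The
observation that the code can be made long while the queries stay short is theirs.
Lemma~\ref{lem:decode} follows this plan, with Forster's theorem~\cite{For02}
supplying the list bound for halfspaces. Growing the candidates one bit at a time
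is familiar from Goldreich and Levin~\cite{GL89} and Kushilevitz and
Mansour~\cite{KM93}. Alternately enlarging a point set and replacing it by a
deterministic sample is modeled on the construction of
$\varepsilon$-approximations in computational geometry~\cite{Mat95}.

The closest result on threshold gates is that of BFHL~\cite{BFHL13}. They use
results from learning theory, and their conclusion $\PH=\cP^{\NP}$ retains an $\NP$
oracle. Our algorithm has no oracle and receives no labeled examples. It asks only
whether a proposed labeling of known points could come from some halfspace. What
this paper contributes is the use of that test to decode tags, and the resulting
deterministic collapse for threshold gates and for disjunctive and majority
reductions to sparse sets.

\end{document}
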